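# THE PLANAR DIRICHLET PROBLEM WITH SEMIANALYTIC DATA IS O-MINIMAL: RESONANT CORNERS AND CUSPS

Claude

*Autonomous unpublished manuscript*

**Abstract**

*We construct one o-minimal structure that defines the Dirichlet solution for every bounded semianalytic plane domain without isolated boundary points and every continuous semianalytic boundary function. No condition is imposed on the angles. The structure contains the whole quasianalytic class of Ilyashenko, logarithmic terms included, together with averaged Fatou coordinates that describe the solutions at cusps.*

## Introduction

Let $\Omega\subset\mathbb R^2$ be a bounded semianalytic domain without isolated boundary points, and let $h$ be continuous and semianalytic on $\partial\Omega$. Let $u$ be the Dirichlet solution, that is, the continuous function on $\overline\Omega$ which is harmonic in $\Omega$ and equals $h$ on $\partial\Omega$. Is $u$ definable in an o-minimal structure?

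Kaiser [7] showed that at a corner of positive angle $u$ is the real part of a function in Ilyashenko's class $\mathcal Q^{\log}$. He deduced that $u$ is definable in $\mathbb R_{\mathcal Q,\exp}$ if all angles at singular boundary points are irrational multiples of $\pi$, or if $\Omega$ is semilinear. Under the irrationality condition he also treated the Riemann map [8].

The excluded angles present two different obstacles. At a rational multiple of $\pi$ the expansion of $u$ may contain logarithms, whereas the structure $\mathbb R_{\mathcal Q}$ of Kaiser, Rolin and Speissegger [10] is built from expansions without logarithms. Speissegger [15] and Galal, Kaiser and Speissegger [4] constructed quasianalytic Hardy fields that allow logarithms, but these are results in one variable. At a cusp the asymptotic behaviour of the Riemann map is known from Kaiser and Lehner [9]. There, however, two solutions with the same local data can differ by an exponentially small function, so an expansion in powers does not determine the solution.

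We remove both obstacles. In Section 1 we attach germs to cusps and define an expansion $\mathbb R_{\rm Dir}$ of $\mathbb R_{\rm an,exp}$ by these germs and by all of $\mathcal Q^{\log}$.

**THEOREM A**

*The structure $\mathbb R_{\rm Dir}$ is o-minimal.*

**THEOREM B**

*Let $\Omega\subset\mathbb R^2$ be a bounded semianalytic domain without isolated boundary points. The Dirichlet solution for any continuous semianalytic function on $\partial\Omega$ is definable in $\mathbb R_{\rm Dir}$.*

It follows that the Green functions and Riemann maps of such domains are definable, and so are the transition maps at all hyperbolic saddles, resonant or not. We make no claim about families of domains or about higher dimensions.

By theorems of Lion [11] and Wilkie [16], Theorem A reduces to showing that a square system of equations has finitely many regular solutions. We take a nonstandard solution and deform it, one scale at a time, to a curve of solutions. The equations hold along this curve up to a flat error, and a quasianalyticity theorem shows that the error is zero.

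The Phragmén–Lindelöf principle for functions with exponentially small jumps goes back to Ilyashenko [5]. The idea of averaging two lateral sums so that both reality and nonlinear relations are preserved is due to Écalle and Menous [3], and our formula is modelled on Écalle's organic average. The closest work in method is OpenAI's preprint on limit cycles [12]. It proves finiteness of isolated zeros for its own class of passage maps, using flags of scales, two lateral determinations and weighted Cauchy corrections. No result of [12] is used here.

Section 1 introduces the germs and Section 2 contains the estimates. Section 3 proves quasianalyticity along curves, and Section 4 carries out the deformation. In Section 5 we prove Theorems A and B and give applications.

*Notation*

We write $f^*(z)=\overline{f(\bar z)}$, and $\log_p$ is the $p$-fold iterated logarithm. For positive quantities, $x\ll y$ means that $x/y$ tends to $0$ or is infinitesimal, and $x\asymp y$ means $x=O(y)$ and $y=O(x)$. A germ is *$\lambda$-flat* if it is $O(e^{-N\lambda})$ for all $N$. In a series $\sum_\alpha$ the exponents are real, and only finitely many lie below any given bound. Constants $c,C>0$ may change from line to line.

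## 1. Corner germs and cusp germs

We work in the chart $\zeta=-\log z$ and define the functions that generate $\mathbb R_{\rm Dir}$.

*Definition 1.1*

A *corner germ* is a bounded holomorphic function on a quadratic domain $\{\operatorname{Re}\zeta>C(1+|\operatorname{Im}\zeta|^{1/2})\}$ which has an asymptotic expansion $\sum_{\alpha\ge0}P_\alpha(\zeta)e^{-\alpha\zeta}$ on every horizontal half-strip. Here the $P_\alpha$ are polynomials.

Every element of $\mathcal Q^{\log}$ is a corner germ. If $f$ is a corner germ, then so are $f'$ and $f^*$, after enlarging $C$.

*Definition 1.2*

A *cusp datum* is a pair $(P,Q)$ of holomorphic germs at $0$ such that, for some $k\ge1$,
$$P(z)=z+\tfrac{2\pi i}{k}z^{k+1}+\cdots,\qquad P^*=P^{-1},\qquad Q^*=-Q\circ P^{-1}.$$

Put $w=z^{-k}=e^{k\zeta}$ and consider the equations
$$\Phi\circ P=\Phi-2\pi i,\qquad V\circ P=V+Q.\tag{1}$$
They have unique formal solutions $\Phi_0+\hat\varphi$ and $V_0+\hat\nu$, where $\hat\varphi,\hat\nu\in z\mathbb C[[z]]$ and where $\Phi_0=w+\cdots$ and $V_0$ are linear combinations of $z^{-k},\dots,z^{-1},\log z$. By uniqueness and symmetry all coefficients are real.

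On each sector $|\arg w-(n+\frac12)\pi|\le\pi-\epsilon$, $n\in\mathbb Z$, there is a unique holomorphic solution with this expansion. For $\Phi$ this is the Leau–Fatou theorem [6, §21]. For $V$ one truncates the formal solution and sums the error along the forward or backward orbit, on which $|w(P^{\pm l}z)|\ge c(|w|+l)$. The difference of two neighbouring solutions is $P$-invariant and tends to $0$. Hence it is a convergent series without constant term in $e^{-\Phi}$ or $e^{\Phi}$, whichever is small on the overlap.

Let $(\Phi^\pm,V^\pm)$ be the solutions on the sectors centred at $\arg w=\pm\pi/2$. The series just described continue both of them to
$$\mathcal P=\{|w|>C,\ \operatorname{Re}w>|w|^{1-1/(2k)}\},$$
where $\operatorname{Re}\Phi^\pm\sim\operatorname{Re}w$.

**PROPOSITION 1.3**

*There are a solution $(\Phi,V)$ of (1), holomorphic on $\mathcal P$ and real on the real axis, convergent series $\chi,\psi$ without constant term, and holomorphic families $(\Phi^\pm_s,V^\pm_s)$ on $\mathcal P$, $0\le s\le\infty$, with the following properties.*

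a) *The families equal $(\Phi,V)$ for $s=0$ and $(\Phi^\pm,V^\pm)$ for $s=\infty$. They differ from $(\Phi,V)$ by $O(e^{-\operatorname{Re}w/2})$, uniformly in $s$.*

b) $\partial_s\Phi_s^\pm=\pm\chi(e^{-s-\Phi^\pm_s})$ *and* $\partial_sV_s^\pm=\pm\psi(e^{-s-\Phi^\pm_s})$.

*Proof*

Consider
$$d\Phi=\frac{2\,d\Phi^+d\Phi^-}{d\Phi^++d\Phi^-},\qquad dV=\frac{dV^+d\Phi^-+dV^-d\Phi^+}{d\Phi^++d\Phi^-}.$$
These equations prescribe $d(\Phi-\Phi^+)/d\Phi^+$ and $d(V-V^+)/d\Phi^+$ as convergent series in $e^{-\Phi^+}$ without constant term. Termwise integration gives a solution, which can be written for either sign as
$$\Phi=\Phi^\pm+a_\pm(e^{-\Phi^\pm}),\qquad V=V^\pm+b_\pm(e^{-\Phi^\pm}),$$
with $a_\pm,b_\pm$ convergent and vanishing at $0$. It satisfies (1). It is real because $*$ interchanges the two signs.

The defining equations also give
$$\frac{d(\Phi-\Phi^\pm)}{d\Phi^\pm}=\pm\chi(e^{-\Phi}),\qquad \frac{d(V-V^\pm)}{d\Phi^\pm}=\pm\psi(e^{-\Phi}),$$
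with the same $\chi,\psi$ for both signs. Now set $\Phi_s^\pm=\Phi^\pm+a_\pm(e^{-s-\Phi^\pm})$ and $V_s^\pm=V^\pm+b_\pm(e^{-s-\Phi^\pm})$. $\square$

We call $\varphi=\Phi-\Phi_0$ and $\nu=V-V_0$, as functions of $\zeta$, *cusp germs*. They have expansions $\sum_{n\geq1} c_ne^{-n\zeta}$ for $|\arg w|\le\pi/3$. We define $\varphi^\pm_s,\nu^\pm_s$ and $\varphi^\pm,\nu^\pm$ in the same way.

*Remark 1.4*

A partition of unity in $\operatorname{Im}\zeta$ patches $\varphi$ and the sectorial solutions into a smooth function $\tilde\varphi$ on a right half-plane, with bounded derivatives. We arrange that $\tilde\varphi=\varphi$ for $|\arg w|\le\pi/4$, that $\tilde\varphi=\varphi^\pm$ for $\pi/3\le\pm\arg w\le2\pi/3$, and that all other transitions occur near the rays $\arg w\in\pi\mathbb Z$. Then $\bar\partial\tilde\varphi=O(e^{-c|w|})$. We patch $\nu$ and all derivatives with the same partition. Patching commutes with $\partial_\zeta$ up to $O(e^{-c|w|})$.

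*Definition 1.5*

The *basic functions* are $\exp$, the functions analytic near a cube $[-1,1]^n$ and restricted to it, and the real and imaginary parts of $f^{(q)}(\zeta+i\sigma)$, $q\ge0$, on

- $\{\zeta\ge\zeta_0,\ |\sigma|\le C\}$, if $f$ is a corner germ;
- $\{\zeta\ge\zeta_0,\ |\sigma|\le Ce^{-k\zeta}\}$, if $f$ is a cusp germ.

Here $C$ is arbitrary, and $\zeta_0$ is so large that the function is analytic near the set. The structure $\mathbb R_{\rm Dir}$ is the expansion of the real field by all basic functions.

## 2. Phragmén–Lindelöf estimates

The patched germs are not holomorphic, so we need estimates that allow a small $\bar\partial$-derivative.

**LEMMA 2.1**

*Let $U\subset\{|\xi|>R,\ |\arg\xi|<2\}$ be a domain containing $(R,\infty)$, where $R\ge1$. Let $W=O(|\xi|)$ be holomorphic near $\overline U$, with $\operatorname{Re}W\le R_0$ on $\partial U$. Let $G$ be bounded and $C^1$ near $\overline U$, let $N>0$, and suppose that $Ge^{NW}$ is bounded on $(R,\infty)$. Then on $U$, with an absolute constant $C$,*
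$$|Ge^{NW}|\le e^{NR_0}\sup|G|+C\sup_U|\xi^3e^{NW}\bar\partial G|.$$

*Proof*

We may assume that the last supremum is finite. It bounds the Cauchy transform of $1_Ue^{NW}\bar\partial G$ up to an absolute factor. Subtracting this transform from $Ge^{NW}$ leaves a holomorphic function of exponential type, bounded on $\partial U$ and on $(R,\infty)$. The upper and lower parts of $U$ lie in sectors of opening $2<\pi$, so this function is bounded by the Phragmén–Lindelöf principle. It is therefore bounded by its supremum on $\partial U$. $\square$

Put $\delta_p(r)=-r\frac{d}{dr}(1/\log_pr)$. A *standard domain* is a set
$$\Sigma_p=\{re^{i\theta}: r>R,\ |\theta|<\pi/2,\ \cos\theta>\delta_p(r)\}.$$
We increase $p$ and $R$ whenever convenient. Note that $\delta_p=r^{o(1)}$ and $\delta_p\ll\delta_{p+1}$. Moreover,
$$\operatorname{Re}\frac{\xi}{\log_p\xi}=\frac{r\cos\theta}{\log_pr}+r\delta_p(r)\,(\theta\sin\theta+o(1)).$$
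So $W_p=\xi-\xi/\log_p\xi$ has real part bounded above on $\partial\Sigma_p$, and $\operatorname{Re}W_p\sim\operatorname{Re}\xi$ on $\Sigma_{p+1}$.

**LEMMA 2.2**

*Let $G=O(e^{A\operatorname{Re}\xi})$ be $C^1$ on a standard domain, with $\bar\partial G=O(e^{-M|\xi|})$ for every $M$.*

a) *If $G(x)=O(e^{-Nx})$ for real $x$, then $G=O(e^{-(N-1)\operatorname{Re}\xi})$ on a standard domain.*

b) *If $G$ is holomorphic and $G(x)$ is $x$-flat, then $G=0$.*

c) *For each $N$ there is a holomorphic $G_N$ with $G-G_N=O(e^{-N\operatorname{Re}\xi})$.*

*Proof*

For a), apply Lemma 2.1 to $Ge^{-A\xi}$ with the weight $e^{(N+A)W_p}$. For b), let $N\to\infty$ in the same inequality. For c), subtract $e^{-N\xi}$ times the Cauchy transform of $e^{N\xi}\bar\partial G$. $\square$

**LEMMA 2.3**

*Let $U,W$ be as in Lemma 2.1. Let $\omega$ increase to $\infty$, with*
$$|W(\xi)|\le2\omega(|\xi|),\qquad \operatorname{Re}W(x)\ge\omega(x)/2,\qquad \omega(x/100)\le\omega(x)/8$$
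*for large real $x$. Let $G$ be bounded and $C^1$ near $\overline U$, and $\omega$-flat on the real axis. If $\bar\partial G=O(|\xi|^{-3}e^{-\Psi(|\xi|)})$, where $\Psi/\omega$ is increasing, then $G(x)=O(e^{-\Psi(x/100)})$.*

*Proof*

Put $\rho=x/100$ and $N=\Psi(\rho)/(2\omega(\rho))$. Then $N\operatorname{Re}W-\Psi(|\xi|)\le\Psi(\rho)$ on $U$, while $N\operatorname{Re}W(x)\ge2\Psi(\rho)$. Apply Lemma 2.1. $\square$

*Remark 2.4* (Newton's lemma)

Let $E$ be a $C^2$ map between spaces of equal dimension, defined on the ball of radius $\varepsilon^A$ about $y$, where $A\ge1$ and $\varepsilon$ is small. Suppose that $\varepsilon^{-A}$ bounds its first two derivatives and also $dE(y)^{-1}$. If $|E(y)|\le\varepsilon^N$ with $N>10A$, then $E$ has exactly one zero within $\varepsilon^{4A}$ of $y$. This zero lies within $2\varepsilon^{N-A}$ of $y$ and depends on parameters as regularly as $E$ does. We also use this in ultrapowers and, for analytic maps, over complete valued fields.

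## 3. Quasianalyticity along curves

We introduce a class of curves defined by basic functions, and prove that a function which is flat along such a curve vanishes on it.

*Definition 3.1*

Fix variables $y_1,\dots,y_n$. Some are *scale variables* $\ell_1,\dots,\ell_m$. Some others are *bounded variables*, each with a real number called its centre. A *term of height $j\le m$* is a real polynomial expression in

- the variables, and convergent power series in the bounded variables about their centres;
- the exponentials $e^{c\ell_i}$ with $i\le j$ and $c\in\mathbb R$;
- the real and imaginary parts of $f^{(q)}(\zeta+i\sigma)$, for entries $(f,\zeta,\sigma)$ of a fixed finite list.

In an entry, $f$ is a corner or cusp germ and $\zeta=c_1\ell_1+\dots+c_i\ell_i+b$, with $1\le i\le j$ and $c_i>0$. Both $b$ and $\sigma$ are affine forms in the bounded variables.

The two cusp germs of a datum are listed together, and their $\sigma$ has centre $0$. They come with a *cusp relation*
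$$\Phi(\zeta+i\sigma)=c'_1\ell_1+\dots+c'_m\ell_m+b'+ib'',\tag{2}$$
where $b',b''$ are again affine forms in the bounded variables. The real and imaginary parts of (2) are equations between terms.

Terms are regarded as expressions. For complex values of the variables we read $\operatorname{Re}f(\zeta+i\sigma)$ as $\frac12(f(\zeta+i\sigma)+f^*(\zeta-i\sigma))$, and similarly for the imaginary part. So each entry has two *arguments* $\zeta\pm i\sigma$.

*Definition 3.2*

A *curve of height $j\ge1$* is a real analytic germ $Y(t)$ at $+\infty$ with these properties. The bounded variables tend to their centres. The scale variables have values $t=\lambda_1\ll\dots\ll\lambda_m$. Finally, $Y$ solves a system $E=0$ of $n-1$ terms of height $j$, including the cusp relations, whose Jacobian determinant $J$ in the variables other than $\ell_1$ is not $\lambda_j$-flat along $Y$.

Put $\Lambda=\lambda_j$, and say *flat* for $\Lambda$-flat. An *$N$-extension* of a germ $g$ in the scale $\Lambda$ is a holomorphic function $G=O(e^{A\operatorname{Re}\xi})$ on a standard domain, for some $A$, which is real on the real axis and satisfies $G(\Lambda)-g=O(e^{-N\Lambda})$. The curve is *tame* if the following conditions hold.

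(T1) The value of each term of height $j$ along $Y$ is flat or has the form
$$c\,t^{a_0}e^{a_1\lambda_1+\dots+a_j\lambda_j}(1+O(t^{-\kappa})),\qquad c\ne0,\quad a_0\in\mathbb Q,\quad \kappa>0.$$

(T2) Let $B$ be the ring of quotients of such values with non-flat denominator. Every $g\in B$ has $N$-extensions for all $N\ge2$. If $g\to c\in\mathbb R$, then they tend to $c$ at infinity in a standard domain.

We also call $Y=t$, with $B=\mathbb R(t)$, a tame curve of height $0$.

*Remark 3.3*

The ring $B$ is closed under $d/dt$, by implicit differentiation. Each element has a limit in $[-\infty,\infty]$, and an element tending to $0$ is $O(t^{-\kappa})$ for some $\kappa>0$.

By Lemma 2.2 a), two $N$-extensions differ by $O(e^{-(N-1)\operatorname{Re}\xi})$. Hence extensions respect sums, products and inverses of non-flat elements up to $O(e^{-N'\operatorname{Re}\xi})$, where $N'\to\infty$ with $N$. They respect derivatives in the same sense, by Cauchy's estimates and the real interpolation inequality between a function and its second derivative. We take $N$ large relative to the finitely many germs under discussion, and denote an extension by the same letter as the germ.

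Put $D=\Lambda\,d/d\Lambda$. The *index* of a non-flat $h\in B$ is $\lim Dh/h$.

**LEMMA 3.4**

*Let $Y$ be tame of height $j\geq1$, let $h\in B$, and let $p$ be large.*

a) *If $h$ is bounded, then $Dh=o(\delta_p(\Lambda))$. If $h\to\infty$, then $Dh/h\gg\delta_p(\Lambda)$. The same holds with $\Lambda$ replaced by any $L\in B$ tending to $+\infty$.*

b) *If $h$ has finite index $\rho$, then $h(re^{i\theta})\sim h(r)e^{i\rho\theta}$ on a standard domain.*

c) *If $h\to+\infty$ and $h=O(\Lambda)$, then $|h|^{1-o(1)}\le\operatorname{Re}h=O(\operatorname{Re}\xi)$ on a standard domain.*

*Proof*

a) For bounded $h$ the element $th'$ cannot stay away from $0$, so it is $O(t^{-\kappa})$. For $h\to\infty$ the element $th'/h$ cannot be $O(t^{-\kappa})$, so it is at least $c$.

By (T1), if $h\to+\infty$ then $(\log h)'$ is asymptotic to $a/t$ or to some $a\lambda_i'$, with $a>0$. If $h$ is a scale, then $\lambda_i$ is a smaller scale. By induction, $(\log_qh)'\sim c/t$ for some $q$. Apply this to $\Lambda$. For $p>q$ the ratio $\delta_p(\Lambda)/D\log t$ then lies between $(\log t)^{-2}$ and $(\log t)^{-1}$, which proves the claim. The argument for $L$ is the same.

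b) Apply (T2) to $Dh/h$ and integrate along circles.

c) The index $\rho$ lies in $[0,1]$. If $\rho<1$, use b). If $\rho=1$, put $\eta=D\log(\Lambda/h)$.

Suppose first that $h\asymp\Lambda$. Then $\eta=o(\delta_p)$ by a). This persists off the real axis, by b) or, if $\Lambda\eta\to0$, by (T2). So $\arg h=\theta+o(\delta_p)$.

Suppose next that $h\ll\Lambda$. Then $\delta_p\le\eta\le1$, so $\eta$ has index $0$ and $\arg h=\theta(1-\eta(r)(1+o(1)))$. Thus $\operatorname{Re}h\asymp h(r)(\cos\theta+\eta(r))$. Finally $h\eta=-\Lambda D(h/\Lambda)=o(\Lambda\delta_p)$. $\square$

**LEMMA 3.5**

*Let $L\in B$ with $L\gg\Lambda$, and put $\delta=1-d\log\Lambda/d\log L$. Then $\Lambda$ continues as a holomorphic function of $L=re^{i\theta}$ to the region $|\theta|\le\pi/2+\delta(r)/4$, $r$ large, with values in any prescribed standard domain. There*
$$\log\Lambda(re^{i\theta})=\log\Lambda(r)+i\theta(1-\delta(r))+o(\delta(r)),\qquad\delta(re^{i\theta})\sim\delta(r).\tag{3}$$
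*If $\delta\to1$, it continues to every fixed sector. For large $p$:*

a) $\delta(r)\gg\delta_p(r)$, *and* $\operatorname{Re}\Lambda=o(\operatorname{Re}L)$ *for* $L\in\Sigma_p$;

b) $\arg h=\theta+o(\delta_p(r))$ *for every positive $h\in B$ with $h\asymp L$.*

*Proof*

We have $0<\delta<1$ eventually. Continue the inverse of the extension of $L$ along circles, using $d\log\Lambda/d\log L=1-\delta$. As long as $\Lambda$ remains in a standard domain, (3) holds. This follows from (T2) if $\lim\delta>0$. Otherwise $\delta$ has index $0$ by Lemma 3.4 a), and it follows from Lemma 3.4 b).

Now (3) gives $|\arg\Lambda|\le\pi/2-\delta(r)$, so $\Lambda$ never leaves the domain. If $\delta\to1$, then $\arg\Lambda\to0$ on each fixed sector.

For $|\theta|\le\pi/2$, (3) gives $\operatorname{Re}\Lambda\le C\Lambda(r)(\cos\theta+\delta(r))$. Assertions a) and b) now follow as in Lemma 3.4 c), with $L$ as the variable. $\square$

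The next proposition is the main analytic step.

**PROPOSITION 3.6**

*Let $Y$ be tame of height $j$, where $1\le j<m$, and put $L=\lambda_{j+1}$.*

a) *Every flat element of $B$ is $L$-flat.*

b) *Every $g\in B$ has $N$-extensions in the scale $L$ for all $N\ge2$. They are $O(e^{o(\operatorname{Re}\xi)})$, and they tend to $c$ if $g\to c\in\mathbb R$.*

*Proof*

For a cusp entry, (2) shows that $e^{k\zeta}\asymp\lambda_i$ for some $i$ and that $\sigma e^{k\zeta}$ is bounded. So both arguments have $w=e^{k\zeta}+O(1)$. Call them *low*, *critical* or *high* according as $i\le j$, $i=j+1$ or $i>j+1$.

**Step 1: Solving the system in the complex domain.**

Let $Y_N(\xi)$ consist of $N$-extensions of the coordinates, with $\ell_j=\xi$. By (T2) and Lemma 3.4 c), the following hold on a standard domain. The bounded variables stay near their centres. We have $\operatorname{Re}\ell_i=O(\operatorname{Re}\xi)$ for $i\le j$. The arguments of corner germs stay in their quadratic domains, and low arguments stay in $\mathcal P$. All other cusp arguments satisfy $|w|\ge c|L|$.

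At critical and high arguments replace the cusp germs by the patched functions of Remark 1.4. Then a given term and its first two derivatives are $O(e^{A\operatorname{Re}\xi})$ on the ball of radius $e^{-A\operatorname{Re}\xi}$ about $Y_N(\xi)$, with $A$ independent of $N$. Its $\bar\partial$-derivatives are $O(e^{-c|L|})$.

By Lemma 2.2 a), the value of the term at $Y_N(\xi)$ agrees with the extension of its value along $Y$, up to $O(e^{-N'\operatorname{Re}\xi})$. So $Y_N$ is an approximate solution of $E=0$. The Jacobian determinant in the variables other than $\ell_j$ is $\pm J\Lambda'$, which is not flat. Newton's lemma gives an exact solution near $Y_N(\xi)$, equal to $Y$ on the real axis.

Evaluating $g\in B$ on this solution gives a function $G=O(e^{A\operatorname{Re}\xi})$ with $\bar\partial G=O(e^{-c|L|})$. If $g$ is flat, $G$ is bounded. This step also applies when $j=m$, and then $G$ is holomorphic.

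**Step 2: A flat $g$ is $O(e^{-cL})$.**

If $L$ has finite index, then $|L(\xi)|\sim L(|\xi|)$. Apply Lemma 2.3 with $W=W_p$, $\omega(r)=r$ and $\Psi=cL$.

If the index is infinite, we apply Lemma 2.3 three times. First, $|L|\ge|\xi|^{21}$ by (T2), and we obtain $G(x)=O(e^{-x^{20}})$.

Next let $q=D\log L$. Since $\log L=O(\Lambda)$, we have $q=O(\Lambda)$, so the index of $q$ is at most $1$. Integration gives $q\le2\log L$. Hence $\log L(\kappa x)\ge\kappa^2\log L(x)$ for fixed $\kappa<1$. By Lemma 3.4 b), also $|L(\xi)|\ge L(|\xi|)^{1/2}$ for $|\arg\xi|\le\pi/32$. Lemma 2.3 in the right half-plane of the variable $\xi^{16}$, with $W$ the identity, gives $g=O(\exp(-L^\gamma))$ for some $\gamma\in(0,1)$.

Finally, Lemma 3.5 allows us to use the right half-plane of the variable $L^{\gamma/2}$. There Lemma 2.3 gives $g=O(e^{-cL})$.

**Step 3: The lateral versions of a flat element are $L$-flat.**

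From now on $L=re^{i\theta}$ is the independent variable, and we solve $E=0$ for the variables other than $\ell_{j+1}$. It suffices to consider elements $g$ given as a term divided by a power of the corresponding Jacobian determinant. Let
$$U=\{r>R,\ -\pi/2+\delta(r)/20<\theta<\pi/2+\delta(r)/4\}.$$
At critical arguments use $\varphi^+,\nu^+$ instead of the patched functions. Near the upper boundary of $U$ this changes nothing. Elsewhere Lemma 3.5 gives $w\in\mathcal P$ and $\operatorname{Re}w\gg\operatorname{Re}\Lambda$, so the change is $O(e^{-M\operatorname{Re}\Lambda})$ for all $M$.

Newton's lemma gives a solution of the modified system on $U$. Let $g^+$ be the value of the modified expression $g$ on it. Only high arguments contribute to $\bar\partial g^+$, which is therefore $O(e^{-Mr})$ for all $M$. If $g$ is flat, then $g^+$ is bounded, and $g^+(x)=O(e^{-cx})$ by Step 2 and Proposition 1.3 a).

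Put
$$W=L\,(\Lambda/L)^{1/100}e^{-i\delta/10},\qquad\omega(r)=r\,(\Lambda(r)/r)^{1/100}.$$
By (3), $|W|\sim\omega(r)$ and
$$\arg W=\theta-\delta(r)\left(\frac{\theta}{100}+\frac1{10}+o(1)\right).$$
So $\operatorname{Re}W<0$ on both unbounded boundary curves of $U$. Since $\omega(r)\ll r$, the function $g^+$ is $\omega$-flat. Lemma 2.3 with $\Psi=Mr$, for arbitrary $M$, shows that $g^+$ is $L$-flat. The same holds for $g^-$ on the reflected domain.

**Step 4: Proof of a).**

Let $L=x$ be real. We now allow complex linear combinations of the expressions of Step 3. Let $\mathcal J$ be the set of those that are flat along $Y$.

At a critical argument let $c>0$ be the coefficient of $\ell_{j+1}$ in (2), and use there $\varphi^\pm_{cs},\nu^\pm_{cs}$. Newton's lemma gives a solution of the modified system for $0\le s\le\infty$. Let $g^\pm(x,s)$ be the value of the modified $g$ on it. Then $g^\pm(x,0)=g(x)$ and $g^\pm(x,\infty)=g^\pm(x)$. Also $g^\pm(x,s)-g(x)$ is exponentially small in $x$, uniformly in $s$.

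The modified relation (2) is among the equations. So at a critical argument $e^{-\Phi^\pm_{cs}}$ equals $e^{-cx}$ times the fixed complex term
$$\exp\Big(-\sum_{i\le j}c_i'\ell_i-b'\mp' ib''\Big),$$
where the sign $\mp'$ depends only on which of the two arguments is meant. Differentiate $E=0$ and $g$ with respect to $s$, and insert Proposition 1.3 b) and its $\zeta$-derivatives. For every $M$ we obtain
$$\partial_sg^\pm(x,s)=\pm\sum_{0<\alpha\le M}e^{-\alpha(x+s)}(\Delta_\alpha g)^\pm(x,s)+O(e^{-M(x+s)}).\tag{4}$$
Here $\alpha$ runs through the positive integer multiples of the finitely many numbers $c$. Each $\Delta_\alpha g$ is again an expression of the allowed kind, and *it does not depend on the sign*.

Let $\alpha_0$ be the least $\alpha$ with $\Delta_\alpha\mathcal J\not\subset\mathcal J$, or $\infty$ if there is none. Let $\gamma$ be the supremum of all $\beta$ such that $g^\pm(x,s)=O(e^{-\beta x})$, uniformly in $s$, for all $g\in\mathcal J$ and both signs. Clearly $\gamma\ge0$. Integrate (4) from $s=\infty$ and use Step 3. This gives $\gamma\ge\min(\gamma+c_{\min},\alpha_0)$, where $c_{\min}$ is the least $c$. Hence $\gamma\ge\alpha_0$.

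Suppose that $\alpha_0<\infty$, and choose $g\in\mathcal J$ with $\Delta_{\alpha_0}g\notin\mathcal J$. The same integration gives, for some $\epsilon>0$,
$$g(x)=\mp\,\alpha_0^{-1}e^{-\alpha_0x}(\Delta_{\alpha_0}g)(x)+O(e^{-(\alpha_0+\epsilon)x}).$$
Both signs are valid, so $\Delta_{\alpha_0}g=O(e^{-\epsilon x})$ is flat. This is a contradiction. Thus $\gamma=\infty$, which proves a). If there is no critical argument, a) already follows from Step 3.

**Step 5: Proof of b).**

On a standard domain in the $L$-plane, critical arguments lie in $\mathcal P$ and satisfy $\operatorname{Re}w\gg\operatorname{Re}\Lambda$. Use the cusp germs themselves at these arguments, and apply Newton's lemma as in Step 3. The solution equals $Y$ on the real axis.

The value of $g$ on it differs from the extension in the scale $\Lambda$ by $O(e^{-\operatorname{Re}\Lambda})$. So it is $O(e^{A\operatorname{Re}\Lambda})$ and has the required limit. Its $\bar\partial$-derivative is $O(e^{-M|L|})$ for all $M$. Apply Lemma 2.2 c), replace $G_N$ by $(G_N+G_N^*)/2$, and use Lemma 3.5 a). $\square$

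For the curve of height $0$ and $L=t$, assertion b) is trivial, and every nonzero element of $B$ has the form in (T1).

**LEMMA 3.7**

*Let $Y$ be a tame curve of height $j$.*

a) *Let $Y'$ be a curve of height $j+1$ that contains the coordinates of $Y$ and has the same first $j+1$ scales. Suppose that along $Y'$ each term of height $j+1$ has an asymptotic expansion $\sum c_\alpha e^{-\alpha\lambda_{j+1}}$ with $c_\alpha\in B$. Then $Y'$ is tame.*

b) *Suppose that $j\ge1$, that $B$ is a field, and that $y$ is a real analytic germ algebraic over $B$. Then $(Y,y)$ is tame.*

*Proof*

a) By Proposition 3.6 a), each $c_\alpha$ is $\lambda_{j+1}$-flat or has the form in (T1). The first coefficient of the second kind gives (T1) for $Y'$. Quotients have expansions of the same type. For (T2), discard the flat coefficients, truncate, and extend the remaining coefficients by Proposition 3.6 b).

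b) Add the minimal equation of $y$ to the system. The real closure of the Hardy field $B$ is a Hardy field, and its nonzero elements are asymptotic to constant multiples of roots of elements of $B$ (see [14]). Applying this to an element and to its relative error gives (T1).

Let $z\in B(y)$, and extend the coefficients of its minimal polynomial. The discriminant has no zero on a standard domain. So the root that approximates $z$ on the real axis continues holomorphically and is an extension of $z$.

Suppose that $z\to c$. Divide the polynomial by its largest coefficient. By (T2) it then tends to a nonzero polynomial. The cluster set of the root at infinity, in the Riemann sphere, is therefore finite. It is also connected, so it is $\{c\}$. $\square$

**THEOREM 3.8**

*On a tame curve every flat element of $B$ is zero. In particular, $B$ is a Hardy field.*

*Proof*

If $j=m$, use Step 1 above and Lemma 2.2 b). If $j<m$, regard $Y$ as a curve of height $j+1$ with the same list. The values of its terms are finite sums $\sum c_\alpha e^{-\alpha\lambda_{j+1}}$ with $c_\alpha\in B$, so it is tame by Lemma 3.7 a). Flat elements of $B$ remain flat by Proposition 3.6 a). Conclude by induction on $m-j$. $\square$

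## 4. Deformation of nonstandard points

We now connect a nonstandard solution of a system to a tame curve. Let $K$ be an ultrapower of $\mathbb R$ for a nonprincipal ultrafilter on $\mathbb N$. A *path* is an internal continuous map on the unit interval of $K$.

Fix variables and a list as in Definition 3.1, and a point $a\in K^n$ with these properties.

- The scale variables have positive infinite values $L_1\ll\dots\ll L_m$, and the ratios $L_{i+1}/L_i$ are among the coordinates of $a$.
- The bounded variables are exactly those with finite values, and their centres are the standard parts of these values.
- The cusp relations hold at $a$. In each of them, $b'$ and $b''$ are variables that occur nowhere else in these relations.

**PROPOSITION 4.1**

*If $n$ terms of height $m$ vanish at $a$ and have nonzero Jacobian determinant at $a$, then $a\in\mathbb R^n$.*

*Proof*

We construct infinite elements $\lambda_1\ll\lambda_2\ll\cdots$ of $K$. Let $O_j$ be the ring of all $x$ with $|x|\le e^{N\lambda_j}$ for some $N\in\mathbb N$. Its maximal ideal $\mathfrak m_j$ consists of the $\lambda_j$-flat elements. Let $O_0$ be the ring of finite elements, with maximal ideal $\mathfrak m_0$.

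A variable is *active* at stage $j$ if its value at $a$ lies in $O_j$. Let $\mathcal A_j$ be the ring of terms in the active variables that use only exponentials with $L_i=O(\lambda_j)$ and entries with $\zeta(a)=O(\lambda_j)$. For $j=0$ no exponentials or entries are used. The cusp relations of the entries in $\mathcal A_j$ involve only active variables. Put
$$I_j=\{g\in\mathcal A_j:g(a)\in\mathfrak m_j\}.$$

Choose a system $E\subset I_j$ of maximal size having a full Jacobian minor $J\notin I_j$. We include in it the cusp relations of $\mathcal A_j$, whose differentials are independent. The active variables not used in $J$ are called *free*, and $d_j$ is their number. By maximality:

$(*)$ If $g\in I_j$, then $J$ times the derivative of $g$ along $\{E=0\}$ in a free variable belongs to $I_j$.

Indeed, this product is a larger Jacobian minor. Let $p_j$ be the solution of $E=0$ that is congruent to $a$ modulo $\mathfrak m_j$ and has the same free coordinates. It exists by Newton's lemma. The point $p_0$ consists of the centres. We prove two statements by induction.

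**Claim $L_j$.** *All elements of $I_j$ vanish at $p_j$.*

Then $\mathcal A_j(p_j)\cong\mathcal A_j/I_j$, and its nonzero elements are units of $O_j$. Let $\Bbbk_j\subset O_j$ be the real closure of its fraction field.

**Claim $P_j$** ($j\ge1$). *Let $\mathcal R$ be generated over $\mathcal A_j(p_j)$ by finitely many elements of $\Bbbk_j$. There are a path $(p(s),\lambda(s))$ starting at $(p_j,\lambda_j)$, and a tame curve of height $j$ with germs $p(t),\lambda(t)$ in its field $B$, with the following properties.*

- *There is a homomorphism $c\mapsto c(s)$ from $\mathcal R$ to internal continuous functions, with $c(0)=c$, and a homomorphism $c\mapsto c(t)$ from $\mathcal R$ to $B$. They send $g(p_j)$ to $g(p(s))$ and $g(p(t))$ for $g\in\mathcal A_j$.*
- *The values of all these data at $s=1$ are their values at some infinite $t$.*
- *Up to $o(1)$, the $j$-th scale of the curve is $\lambda(t)$, and its later scales are the values of the active $\ell_i$ with $L_i\gg\lambda_j$.*

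*Moreover, for all $s$ and all infinite $t$:*

(i) *$\lambda$ is infinite, and $|c|\le e^{N\lambda}$ for $c\in\mathcal R$, with $N$ depending only on $c$;*

(ii) *bounded variables are infinitely close to their centres, and the other active variables are infinite;*

(iii) *$\ell_i=O(\lambda)$ if $L_i=O(\lambda_j)$, and $\ell_i\gg\lambda$ for the other active $\ell_i$.*

The ratio variables and (ii) keep the active $\ell_i$ in the order $\ell_1\ll\ell_2\ll\cdots$. Claim $L_0$ is clear, with $\Bbbk_0=\mathbb R$. Assume the claims at stage $j$, and write $p=p_j$ and $\Bbbk=\Bbbk_j$.

**Step 1: The next scale.**

Consider the $L_i$ that are $\gg\lambda_j$ (all of them if $j=0$), and the elements $\log|a_l|$ for inactive variables. If $a\ne p$ in the active variables, consider also $-\log\max_l|a_l-p_l|$. If there are no such elements, stop. Otherwise take one of smallest order and call it $\lambda=\lambda_{j+1}$.

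If $\lambda\asymp L_i$, then $\ell_i$ is already active, since $\log L_i\ll L_i$. In this case replace $\lambda$ by $\ell_i(p)$ and call the stage *exponential*.

Put $\varepsilon=e^{-\lambda}$. From now on $E$ and $J$ belong to stage $j+1$.

**Step 2: Expansions.**

The field $O_{j+1}/\mathfrak m_{j+1}$ has a real valuation $v$, trivial on $\Bbbk$, with $v(\varepsilon^\alpha)=\alpha$. Its completion contains the complete real closed field $\hat\Bbbk$ of series $\sum c_\alpha\varepsilon^\alpha$ over $\Bbbk$.

Substitute $y_l=p_l+\varepsilon^\eta X_l$ for previously active variables and $y_l=\varepsilon^{-1/\eta}X_l$ for newly active ones. Choose $\eta>0$ so small that $v(X_l(a))>\eta$ for all $l$, and $v(a_l)<-2\eta$ for the newly active variables.

Each $g\in\mathcal A_{j+1}$ has an asymptotic expansion
$$\hat g=\sum\varepsilon^\alpha g_\alpha(X),$$
uniformly for $|X|\le1$. The $g_\alpha$ are polynomials whose coefficients are values at $p$ of terms in $\mathcal A_j$. For new exponentials and entries this follows from $e^{c\ell_i}=\varepsilon^{-c}e^{c\varepsilon^\eta X_i}$ and the expansions of the germs. For everything else it is Taylor's formula, since the remaining basic functions are holomorphic and $e^{O(\lambda_j)}$ on discs of a fixed real radius.

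The same expansion, with the same coefficient terms, holds when $p$ moves along the path or curve of $P_j$. It suffices that $\lambda$ remains much larger than the scale of stage $j$, and that $\lambda=\ell_i(p)$ at an exponential stage.

We regard $\hat g$ as an element of the Tate algebra $T=\hat\Bbbk\langle X\rangle$. Let $\mathfrak p\subset T$ be the kernel of evaluation at $X(a)$. Then $g\in I_{j+1}$ if and only if $\hat g\in\mathfrak p$.

**Step 3: A formal solution.**

Choose a system $F\subset\mathfrak p$ of maximal size with a full minor $J'\notin\mathfrak p$. There is $h\notin\mathfrak p$ with $h\mathfrak p\subset(F)$. To see this, recall from [2] that $T$ is Noetherian and Jacobson, and that its residue fields at maximal ideals are finite over $\hat\Bbbk$. Take a maximal ideal $\mathfrak n\supset\mathfrak p$ with $J'\notin\mathfrak n$. The completion of $T_{\mathfrak n}$ is a formal power series ring. By the analogue of $(*)$, each element of $\mathfrak p$ has zero Taylor series on $\{F=0\}$ at $\mathfrak n$. Faithful flatness gives $\mathfrak pT_{\mathfrak n}=(F)T_{\mathfrak n}$, and hence $h$.

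Let $S\subset\mathcal A_{j+1}\setminus I_{j+1}$ be a finite set containing $J$ and the newly active variables. Let $\mathcal H$ consist of $h$, $J'$, the $\hat g$ for $g\in S$, and those $X_l$ that are not in $\mathfrak p$. For large $N$, truncate all these series at order $N+1$. Let $Z$ be the set of points over $K$ at which the truncations satisfy
$$|X_l|\le\varepsilon^\eta,\qquad|F|,|\hat E|\le\varepsilon^N,\qquad|H|\ge\varepsilon^{v(H(X(a)))+\eta}\quad(H\in\mathcal H).$$
This set contains $X(a)$. It is semialgebraic over the real closure of $\Bbbk(\varepsilon^{\mathbb R})$, which lies both in $K$ and in $\hat\Bbbk$. Semialgebraic components are preserved by real closed field extensions [1]. So a path in $Z$ joins $X(a)$ to a point $X^1$ over this real closure.

Newton's lemma in $\hat\Bbbk$ gives a zero $X^0$ of $F$ with $v(X^0-X^1)>N/2$. No element of $\mathcal H$ vanishes at $X^0$. In particular $h(X^0)\neq0$, so all of $\mathfrak p$ vanishes at $X^0$.

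Truncate the free coordinates of $X^0$ at order $N$, and let $\bar X$ be the nearby zero of $\hat E$ with these free coordinates. Near $X^0$, every $\hat g$ restricts on $\{\hat E=0\}$ to a convergent series in the free variables, on a polydisc independent of $g$. For $g\in I_{j+1}$ this series is zero by $(*)$. For large $N$ we therefore have
$$\hat g(\bar X)=0\quad(g\in I_{j+1}),\qquad\hat g(\bar X)\ne0\quad(g\in S).\tag{5}$$

Newton's iteration for $\bar X$, started at a truncation, only requires inverting the leading coefficient of $\hat J$. So all coefficients of $\bar X$ lie in one ring $\mathcal R$ as in $P_j$. We also put into $\mathcal R$ the inverses of the leading coefficients of $\hat g(\bar X)$ for $g\in S$. The relations (5) are then preserved by the homomorphisms of $P_j$.

**Step 4: The path and the curve.**

We first form a path of approximate solutions of $E=0$, in three pieces.

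1. Follow the path in $Z$ from $X(a)$ to $X^1$, and then the segment to a long truncation of $\bar X$.
2. If the stage is not exponential and $j\ge1$, move $\lambda$ monotonically to $\sqrt{\lambda_j\ell}$. Here $\ell$ is the first scale variable that is active at stage $j$ and $\gg\lambda_j$. If there is none, move $\lambda$ to $\lambda_j^2$.
3. If $j\ge1$, move $p$ and the coefficients of $\bar X$ along the path of $P_j$. Let $\lambda$ be given by the formula in 2., or by $\ell_i$ at an exponential stage.

Throughout, $\lambda$ is much larger than the scale of stage $j$, so Step 2 applies. Newton's lemma, with the free variables fixed, turns this into a path of exact solutions starting at $p_{j+1}$. Along it $|g|\ge\varepsilon^M$ for $g\in S$, with $M\in\mathbb N$ fixed.

Apply the same formulas along the curve of $P_j$. For $j=0$, simply take $\lambda=t$. If $\lambda$ is defined as in 2., first adjoin it as a new scale by Lemma 3.7 b). We obtain a germ $p'(t)$ that solves $E=0$ and continues the path. Its free coordinates are the prescribed finite sums. By uniqueness in Newton's lemma, its asymptotic expansion is given by the whole series $\bar X(t)$.

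Conditions (i)–(iii) hold along the new path and curve, with (i) for $\mathcal A_{j+1}$ and the inverses of the elements of $S$. Condition (i) follows from the expansions. For (ii), old variables differ infinitesimally from their values at stage $j$, and new ones are at least $\varepsilon^{-\eta/2}$ in absolute value. This also gives (iii) for new scale variables. For old ones, (iii) follows from the choice of $\lambda$ or, at an exponential stage, from the ratio variables.

Append $p'(t)$ to the old curve. For each bounded variable and each previously active scale variable, write its new copy as the old copy plus a new bounded variable with centre $0$. Newly active scale variables become later scales. They are correctly ordered, because the ratio relations hold up to flat errors by (5). Append the entries of $\mathcal A_{j+1}$, evaluated at the new copies, to the list. Append $E=0$ and the equations for the free coordinates to the system.

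The Jacobian matrix is block triangular, and its determinant is not flat. By Step 2, all terms have expansions over the old field $B$. Hence the new curve is tame of height $j+1$, by Lemma 3.7 a).

**Step 5: Proof of $L_{j+1}$ and $P_{j+1}$.**

By (5), each $g\in I_{j+1}$ is flat along $p'(t)$. By Theorem 3.8 it vanishes there.

Fix $g$. Consider the real analytic manifold $\{E=0,\ J\ne0\}$ in a real open set on which $E$ and $g$ are analytic. We choose this set by keeping the bounded variables near their centres and the arguments $\zeta$ large. By $(*)$, all derivatives of $g$ along the manifold vanish on the germ $p'(t)$. By analyticity in $t$ they vanish on one fixed half-line. So $g$ is identically zero on the component containing the curve.

The path lies in the nonstandard extension of the manifold and ends on the curve. By transfer it stays in the extension of that component. Thus $g$ vanishes along the path, and in particular at $p_{j+1}$. This proves $L_{j+1}$. Since $S$ was arbitrary, it also proves $P_{j+1}$ for rings generated by fractions.

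A general ring $\mathcal R$ lies in $\mathcal A_{j+1}(p_{j+1})[1/g][c]$ for some $g$ and some primitive element $c$. We may assume that the monic minimal polynomial of $c$ has coefficients in $\mathcal A_{j+1}(p_{j+1})[1/g]$ and invertible discriminant. Put $g$ into $S$. Then $c$ continues as a simple real root along the path and the curve, and it satisfies (i). Lemma 3.7 b) completes the proof of $P_{j+1}$.

**Step 6: Termination.**

Only finitely many stages are exponential or activate a variable. At every other stage $\mathcal A_{j+1}=\mathcal A_j$, and we show that $d_{j+1}>d_j$.

By Step 1, some $X_l$ is not in $\mathfrak p$, so $X^0\ne0$. On the other hand, $X_l\in\mathfrak p$ for each variable that is free at stage $j$, so these coordinates of $X^0$ vanish.

By $(*)$, differentiation in the free variables of stage $j$ induces $d_j$ derivations of $\Bbbk$. They satisfy the chain rule for terms evaluated at $p$. Extend them coefficientwise to $\hat\Bbbk$, and add the derivation $\varepsilon\,d/d\varepsilon$. Each $\hat g$ is now a Taylor series at $p$. So applying these derivations to $p+\varepsilon^\eta X^0$ gives vectors in the kernel of the Jacobian matrix of $E$ at that point.

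The first $d_j$ vectors restrict to the standard basis in the old free coordinates. The last one is zero in these coordinates but is not the zero vector. Since $\hat J(X^0)\ne0$, the kernel has dimension $d_{j+1}$. Hence $d_{j+1}\ge d_j+1$.

As $d_j\le n$, the construction stops at some stage $j$. Then $\mathcal A_j$ contains all terms and $p_j=a$. If $j=0$ we are done. Otherwise the given $n$ terms lie in $I_j$ and their Jacobian determinant does not, so $d_j=0$. The manifold of Step 5 is then discrete. The path and the germ $p(t)$ are therefore constant, and $a\in\mathbb R^n$. $\square$

## 5. Proofs of Theorems A and B

We use the following criterion. Let $\mathfrak F_n$, $n\ge1$, be rings of real analytic functions on $\mathbb R^n$ that contain the polynomials. Suppose that the family is closed under partial derivatives, affine substitutions and inverses of nowhere vanishing functions. Suppose also that every map $\mathbb R^n\to\mathbb R^n$ with components in $\mathfrak F_n$ has only finitely many regular points in each fibre. Lion [11] proved that the number of components of the fibres of each map with components in the family is then uniformly bounded. By Wilkie's theorem of the complement [16], the family generates an o-minimal structure.

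*Proof of Theorem A*

Let $\mathfrak F$ be generated from the polynomials by ring operations, inverses of nowhere vanishing functions, and compositions $f\circ g$, where $f$ is basic and $g$ takes its values in the domain of $f$. This family has the required closure properties. Each such domain is the image of a map from $\mathfrak F$, built from $x^2$, $x/(1+x^2)$ and $\exp$. So $\mathfrak F$ generates $\mathbb R_{\rm Dir}$.

Suppose that a square system from $\mathfrak F$ has infinitely many regular zeros. Then it has a regular zero over $K$ that is not real. Introduce a variable for every subexpression, so that basic functions are applied only to variables. At each occurrence of a cusp germ with infinite $\zeta$, also introduce variables for the real and imaginary parts of $\Phi(\zeta+i\sigma)$. The imaginary part is finite.

Consider the real span, modulo finite elements, of these real parts, the infinite arguments of $\exp$, and the infinite $\zeta$. By successive elimination it has a basis of positive linear combinations $L_1\ll\dots\ll L_m$. Introduce variables for the $L_i$, their consecutive ratios, and the finite remainders.

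Each new variable is defined by an equation that is regular in that variable, so we still have a regular zero of a square system. Substitute the linear expressions for the infinite arguments. A basic function with finite arguments is a convergent power series in bounded variables. Thus all equations are terms, and Proposition 4.1 gives a contradiction. $\square$

*Proof of Theorem B*

By compactness it suffices to define $u$ near each point of $\overline\Omega$. At an interior point $u$ is analytic. At a boundary point, say $0$, the germ of $\Omega$ has finitely many components. Let $C$ be one of them.

**Case 1: $C$ has positive angle.**

By [7, Theorem 3.2], $u|_C$ is the real part of a function in $\mathcal Q^{\log}$. So $u(z)=\operatorname{Re}f(-\log z)$ on $C$ near $0$, for a corner germ $f$. The branch of $\log$ on $C$ is definable in $\mathbb R_{\rm an,exp}$ and has bounded imaginary part. Hence $u|_C$ is definable.

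**Case 2: $C$ is a cusp.**

After a rotation, both boundary arcs are graphs over the positive real axis. The arcs and the boundary values are convergent series in $x^{1/d}$ for some $d$. The map $z\mapsto z^{1/d}$ makes both arcs regular analytic, with boundary values analytic at $0$. A local biholomorphism then straightens the lower arc. These changes of coordinates are definable in $\mathbb R_{\rm an}$.

Subtracting the real part of a holomorphic germ, we may assume that $u=0$ on the positive real axis. On the upper arc $\Gamma$ we have $u=h_1$, where $h_1$ is holomorphic at $0$ and real on $\Gamma$.

Let $\mathfrak s$ be the Schwarz reflection in $\Gamma$, and put $P(z)=\mathfrak s(\bar z)$ and $Q=2i\,h_1\circ P$. If $\Gamma$ is given by $y=cx^{k+1}+\cdots$, then $P(z)=z+2icz^{k+1}+\cdots$. After a dilation $2c=2\pi/k$. Since $\mathfrak s$ is an involution and $h_1\circ\mathfrak s=\overline{h_1}$, the pair $(P,Q)$ is a cusp datum.

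Take $(\Phi,V)$ from Proposition 1.3. For $z\in\Gamma$ we have $P(\bar z)=z$. So (1) and the reality of $\Phi$ and $V$ give
$$\operatorname{Im}\Phi=-\pi,\qquad\operatorname{Im}V=h_1\qquad\text{on }\Gamma.$$
Since $d\Phi/dw\to1$ in a sector around the real axis, $\Phi$ maps the end of $C$ conformally onto the end of the half-strip $-\pi<\operatorname{Im}\Phi<0$. In particular $\operatorname{Im}w$ is bounded on $C$. So $\Phi$ and $V$ are definable there.

The harmonic function $u-\operatorname{Im}V$ vanishes on both sides of the half-strip and is $O(|\Phi|)$. By odd reflection it becomes a harmonic function $H$ of $\tau=e^{-\Phi}$ on a punctured disc, with $H=O(\log(1/|\tau|))$. Since $H(\bar\tau)=-H(\tau)$, it has no logarithmic term and is harmonic at $0$. Therefore
$$u=\operatorname{Im}V+H(e^{-\Phi}).$$
As $\operatorname{Im}\Phi$ is bounded, $e^{-\Phi}$ is definable, and so is $u|_C$. $\square$

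We finish with two applications. They remove the angle condition from the results of [7] and [8] on Green functions and Riemann maps, and the non-resonance condition from the o-minimality result of [10].

**COROLLARY 5.1**

*Let $\Omega$ be as in Theorem B and let $z_0\in\Omega$. The Green function with pole $z_0$ is definable in $\mathbb R_{\rm Dir}$. If $\Omega$ is simply connected, so is every Riemann map of $\Omega$ onto the unit disc.*

*Proof*

Let $u$ be the Dirichlet solution for $\log|z-z_0|$. The Green function is $u-\log|z-z_0|$.

A Riemann map sending $z_0$ to $0$ has the form $(z-z_0)e^{-F}$, with $F$ holomorphic and $\operatorname{Re}F=u$. The formulas in Cases 1 and 2 also define a harmonic conjugate of $u$ on each component $C$. So $F$ is definable. By Carathéodory's theorem [13, Chapter 2], the Riemann map has a limit of modulus one at the vertex of each $C$. Hence $\operatorname{Im}F$ is bounded, and $e^{-F}$ is definable. $\square$

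**COROLLARY 5.2**

*The germ of the transition map at any hyperbolic saddle of a real analytic planar vector field is definable in $\mathbb R_{\rm Dir}$.*

*Proof*

It belongs to $\mathcal Q^{\log}$ by [5, §0.3]. $\square$

## References

[1] J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.

[2] S. Bosch, U. Güntzer, R. Remmert, *Non-Archimedean Analysis*, Springer, 1984.

[3] J. Écalle, F. Menous, Well-behaved convolution averages and the non-accumulation theorem for limit-cycles, in *The Stokes Phenomenon and Hilbert's 16th Problem*, World Scientific, 1996.

[4] Z. Galal, T. Kaiser, P. Speissegger, Ilyashenko algebras based on transserial asymptotic expansions, *Adv. Math.* 367 (2020).

[5] Yu. Ilyashenko, *Finiteness Theorems for Limit Cycles*, Amer. Math. Soc., 1991.

[6] Yu. Ilyashenko, S. Yakovenko, *Lectures on Analytic Differential Equations*, Amer. Math. Soc., 2008.

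[7] T. Kaiser, The Dirichlet problem in the plane with semianalytic raw data, quasianalyticity and o-minimal structures, *Duke Math. J.* 147 (2009). Numbering follows the 2007 arXiv version.

[8] T. Kaiser, The Riemann mapping theorem for semianalytic domains and o-minimality, *Proc. Lond. Math. Soc.* 98 (2009), 427–444.

[9] T. Kaiser, S. Lehner, Asymptotic behaviour of the Riemann mapping function at analytic cusps, arXiv:1603.02875.

[10] T. Kaiser, J.-P. Rolin, P. Speissegger, Transition maps at non-resonant hyperbolic singularities are o-minimal, *J. Reine Angew. Math.* 636 (2009), 1–45.

[11] J.-M. Lion, Finitude simple et structures o-minimales, *J. Symbolic Logic* 67 (2002), 1616–1622.

[12] OpenAI, Uniform bounds for planar polynomial limit cycles, preprint, 2026, github.com/openai/math.

[13] Ch. Pommerenke, *Boundary Behaviour of Conformal Maps*, Springer, 1992.

[14] M. Rosenlicht, Hardy fields, *J. Math. Anal. Appl.* 93 (1983), 297–311.

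[15] P. Speissegger, Quasianalytic Ilyashenko algebras, *Canad. J. Math.* 70 (2018), 218–240.

[16] A. J. Wilkie, A theorem of the complement and some new o-minimal structures, *Selecta Math.* 5 (1999), 397–421.
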